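\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.15in]{geometry}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\Ft}{\mathbb F_2}
\newcommand{\Sk}{\mathcal S}
\newcommand{\CPb}{\overline{\mathbb{CP}}{}^{2}}
\newcommand{\CFK}{\mathit{CFK}}
\newcommand{\HFK}{\widehat{\mathit{HFK}}}
\newcommand{\Kh}{\mathit{Kh}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\PD}{\mathrm{PD}}
\newcommand{\e}{\varepsilon}
\newcommand{\s}{\mathfrak s}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]

\begin{document}

\title{What a fake fishtail remembers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Knot surgery assigns to each knot a smooth $4$-manifold homeomorphic to the
fishtail. We show that this manifold, and even its universal cover, determines
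the Khovanov homology and the knot Floer complex of the knot, up to mirror image.
\end{abstract}

\maketitle

The knot surgery of Fintushel and Stern \cite{FS} turns a knot into a smooth
structure on a $4$-manifold. Seiberg--Witten invariants recover the Alexander
polynomial from the result, but little is known about how much more of the knot
survives. We study this question on one of the smallest manifolds where the
operation is known to have an effect.

The fishtail $F$ is the neighborhood of an immersed $2$-sphere of square zero
with one positive double point. For a knot $K\subset S^3$ with exterior $E_K$,
meridian $\mu$ and longitude $\lambda$, let
$$F_K=(S^1\times E_K)\cup h_\mu ,$$
where $h_\mu$ is a $2$-handle attached along $\mathrm{pt}\times\mu$, with framing
$-1$ relative to the product framing of the $3$-torus $S^1\times\partial E_K$.
The unknot $O$ gives $F_O=F$, and $\mu,\lambda$ identify every $\partial F_K$ with
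$\partial F$. Akbulut's fake fishtail \cite{A1} is $F_K$ for the trefoil, and his
argument applies whenever the Alexander polynomial $\Delta_K$ is not $1$.

\begin{thm}\label{main}
Every $F_K$ is homeomorphic to $F$, and is the exterior of a properly embedded
disc in $S^2\times B^2$. Suppose that $F_K$ and $F_J$ are diffeomorphic, or only
that their universal covers are. Then, after possibly replacing $J$ by its mirror
image, both of the following hold.
\begin{itemize}
\item[(a)] The full knot Floer complexes $\CFK(K)$ and $\CFK(J)$ over $\Ft[U,V]$
are bigraded homotopy equivalent.
\item[(b)] The Khovanov homologies $\Kh(K;k)$ and $\Kh(J;k)$ are isomorphic as
bigraded vector spaces, for every field $k$.
\end{itemize}
\end{thm}

Nothing is assumed about the diffeomorphism on the boundary. Thus the smooth type
of $F_K$ determines the genus of $K$, and its Jones polynomial up to
$t\mapsto t^{-1}$. It separates the square knot from the granny knot, and the
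Conway knot from the Kinoshita--Terasaka knot.

\begin{cor}\label{cor}\
\begin{itemize}
\item[(1)] If $K$ is nontrivial, then no covering space of $F_K$ is diffeomorphic
to the corresponding covering space of $F$.
\item[(2)] Let $K$ be any of the pretzel knots $P(-3,3,2n+1)$, $n\in\Z$, and let
$J$ be any knot. Then $F_J$ is diffeomorphic to $F_K$ if and only if $J$ is $K$ or
its mirror image.
\item[(3)] There are infinitely many knots with $\Delta_K=1$ and with the same
bigraded knot Floer homology whose manifolds $F_K$ are pairwise nondiffeomorphic.
\end{itemize}
\end{cor}

The closest earlier result is due to Levine, Lidman and Piccirillo \cite{LLP}.
They construct closed manifolds with $\pi_1=\Z$ in which knot surgery inside a
fishtail remembers the total dimension of $\HFK(K)$. We regard the fact that $F_K$
itself is fake for every nontrivial $K$ as implicit in their work and \cite{A1}.
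That dimension and the Alexander polynomial do not separate the two pairs above,
nor any two of the knots in (2) or in (3). Part (b) uses no gauge theory or
holomorphic curves, so it also distinguishes Akbulut's example, and infinitely
many others, without them.

The proof combines two known ideas. One is to compare cross sections of an
infinite cyclic cover by Floer homology, as in \cite{LR,LLP}; for related
invariants of ends see \cite{Ga,T}. The other is Nahm's \cite{N}: blowing up a
point of a surface kills its meridian but leaves its Khovanov map unchanged. This
rests on work of Ren and Willis \cite{R,RW}. The first sentence of the theorem is
in \cite{A1} for the trefoil (see also \cite{A3}), and we prove it for
completeness. We do not use the recently announced exotic $4$-spheres, for which
see \cite{AP}.

We do not decide whether $F_K$ determines every knot $K$ up to mirror image and
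reversal. This, and the case of the cusp, are discussed in Remark~\ref{last}.

\section{Floer and Khovanov invariants}

Manifolds are smooth and oriented. By a \emph{cobordism} between oriented knots
$K$ and $J$ we mean a pair $(W,A)$, where $W$ is a simply connected cobordism from
$S^3$ to $S^3$ and $A\subset W$ is an oriented annulus from $K$ to $J$. We often
drop $A$ from the notation.

Let $N$ be the disc bundle over $S^2$ with Euler number $-1$ and let $D$ be a
fiber, so that $\partial(N,D)=(S^3,O)$. In $(I\times S^3,I\times K)$ replace a
standard ball pair, centered at an interior point of the annulus, by $(N,D)$. Call
the resulting cobordism $P_K$. It is the blow-up of the product at a point of
$I\times K$, and the exceptional sphere meets the annulus once. Write $P_K^m$ for
$m$ copies stacked end to end. Orient its exceptional classes $e_1,\dots,e_m$ so
that $e_j\cdot A=1$.

The complex $\CFK(K)$ of a knot with two base points $w,z$ is a bigraded complex
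over $\Ft[U,V]$, where $U$ and $V$ have degrees $(-2,0)$ and $(0,-2)$. Its
homotopy type does not depend on the orientation of $K$. Setting $U=V=0$ and
taking homology gives $\HFK(K)$, and $\CFK(O)=\Ft[U,V]$. A \emph{decoration} of $A$
is a pair of arcs from $K$ to $J$ which cut $A$ into two rectangles, one
containing the $w$ points and the other the $z$ points. To a decorated cobordism
with a spin$^c$ structure $\s$, Zemke assigns a map
$f_{W,\s}:\CFK(K)\to\CFK(J)$, well defined up to homotopy.

\begin{thm}[\cite{Z1,Z2}]\label{zemke}\
\begin{itemize}
\item[(1)] These maps belong to a TQFT for decorated link cobordisms, whose ends
may be disconnected or empty. Products induce the identity, disjoint unions induce
tensor products, and gluing along $3$-spheres induces composition.
\item[(2)] The bidegree of $f_{W,\s}$ is
$$\Bigl(\frac{c_1(\s)^2-2\chi(W)-3\sigma(W)}4,\;
\frac{(c_1(\s)-2\PD[A])^2-2\chi(W)-3\sigma(W)}4\Bigr).$$
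\item[(3)] If $W$ is negative definite, $f_{W,\s}$ induces an isomorphism on
homology once $U$ and $V$ are inverted.
\end{itemize}
\end{thm}

We will meet cobordisms whose underlying manifolds are not known to be standard.
For Khovanov homology we therefore use the skein lasagna modules of \cite{MWW},
with the conventions of \cite{MN,RW}. Fix a field $k$. For a framed oriented link
$L\subset S^3$ let $H(L)$ be its $\mathfrak{gl}_2$ homology over $k$. This is the
Khovanov homology of the mirror image of $L$, with the same homological grading
$h$, and with the quantum grading $q$ reversed and shifted according to the
framing. For any framing, $H(O)=k[X]/(X^2)$ lies in $h=0$, and the $q$-degrees of
$1$ and $X$ differ by $2$.

Let $M$ be a compact $4$-manifold and $L\subset\partial M$ a framed oriented link.
A \emph{filling} is a framed oriented surface in the complement of finitely many
interior balls, whose boundary consists of $L$ and a link $L_i$ on each ball,
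together with labels in the groups $H(L_i)$. The module $\Sk(M;L)$ is spanned by
fillings, modulo isotopy, multilinearity, and the replacement of the part of a
filling inside a ball by its value under the cobordism maps of $H$. The bidegree
$(h,q)$ of a filling is the sum of the bidegrees of its labels and $(0,-\chi)$,
where $\chi$ is the Euler characteristic of the surface. We have
$\Sk(B^4;L)=H(L)$. The module $\Sk(M)=\Sk(M;\emptyset)$ has a third grading, by
$H_2(M;\Z)$.

\begin{thm}[\cite{MN,R,RW}]\label{lasagna}\
\begin{itemize}
\item[(1)] Attaching a $4$-handle induces an isomorphism on $\Sk$. Disjoint union
of fillings induces an isomorphism
$\Sk(M_1;L_1)\otimes\Sk(M_2;L_2)\to\Sk(M_1\natural M_2;L_1\sqcup L_2)$.
\item[(2)] The empty filling is nonzero in $\Sk(\CPb)$. In the homology classes
$0$ and $\pm e$, where $e$ is a generator, $\Sk(\CPb)$ vanishes for $h>0$.
\item[(3)] Write the class of the fiber $D$ in $\Sk(N;O)=\Sk(N)\otimes H(O)$ as
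$u\otimes 1+v\otimes X$. Then $u\neq0$.
\end{itemize}
\end{thm}

Part (1) is \cite[Proposition 2.1 and Theorem 1.4]{MN}. For the vanishing in (2),
the formula of \cite[Theorem 1.1]{MN} presents the summand of class $ae$ as a
quotient of a sum of Khovanov homologies, shifted only in $q$. The links involved
are the positive torus links $T(n,n)$ with $(n-a)/2$ components reversed. For
$|a|\le1$ the reversal lowers $h$ by $\lfloor n^2/2\rfloor$, and $\Kh(T(n,n))$
vanishes above that degree \cite[Theorem 2.1]{R}. The two nonvanishing statements
come from \cite[Section 6.11]{RW}. There a functional on $\Sk(\CPb)$ is used to
define Khovanov maps for surfaces in a blow-up, over any field. For the empty
surface the map is $\pm\id$. For a surface meeting the exceptional sphere once it
is the map of the blown down surface (see also \cite[Section 3]{N}). Applied to
$D$, this says that the functional takes the value $\pm1$ on $u$.

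Since $D$ is homogeneous, $u$ and $v$ have $h=0$ and class $\pm e$, and they lie in
$q$-degrees which differ by $2$.

\section{Handlebody of $F_K$}

We begin with a symmetry. Let $\rho$ be a reflection of $S^3$ and put
$\bar K=\rho(K)$. The map $(z,x)\mapsto(\bar z,\rho(x))$ from $S^1\times E_K$ to
$S^1\times E_{\bar K}$ preserves the orientation, the unoriented attaching circle
of $h_\mu$, and its product framing. Hence it extends to a diffeomorphism
\begin{equation}\label{flip}
F_K\cong F_{\bar K}
\end{equation}
which reverses the $S^1$ direction.

Let $h_\theta$ be a $2$-handle attached along
$S^1\times\mathrm{pt}\subset S^1\times\partial E_K$, away from $h_\mu$, with the
product framing.

\begin{lem}\label{disc}
$F_K\cup h_\theta$ is diffeomorphic to $S^2\times B^2$. So $F_K$ is the exterior of
a properly embedded disc in $S^2\times B^2$, namely the cocore of $h_\theta$.
\end{lem}

\begin{proof}
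View $E_K$ as the exterior of a knotted arc in $B^3$, and let $R$ be the annulus
$E_K\cap\partial B^3$. The exterior of the spin of $K$ in $S^4$ is
$M=(S^1\times E_K)\cup(B^2\times R)$. Since $R$ is a disc with a band, $B^2\times R$
consists of $h_\theta$ and a $3$-handle. Attach $h_\mu$ away from $S^1\times R$. Its
attaching circle is $\mathrm{pt}\times S^1$ in $\partial M=S^2\times S^1$ and its
framing is odd. So $M\cup h_\mu$ is the Gluck twist on the spun knot, with a ball
removed. The Gluck twist on a spun knot is $S^4$ \cite{Gl}, so $M\cup h_\mu=B^4$.
Taking off the $3$-handle removes a neighborhood of a properly embedded arc from
$B^4$. Such an arc is unknotted, and what remains is $S^2\times B^2$.
\end{proof}

The meridian normally generates the knot group. Hence $\pi_1(F_K)=\Z$, generated
by the $S^1$ factor. The universal cover $\widetilde F_K$ is $\R\times E_K$ with a
$2$-handle attached along $\{j+\frac12\}\times\mu$, with framing $-1$, for each
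$j\in\Z$. Let $(Z_K,A_K)$ be the union of a doubly infinite stack of copies of
$P_K$.

\begin{lem}\label{cover}
$\widetilde F_K$ is the exterior of $A_K$ in $Z_K$. In particular
$\partial\widetilde F_K\cong\R\times S^1\times\partial B^2$, and $\mu$ is the class
of the last factor.
\end{lem}

\begin{proof}
The exterior of a flat disc in a $4$-ball is a collar on the solid torus
$S^3-\nu(O)$. The exterior of $D$ in $N$ is the part of the bundle over a disc.
This is a $2$-handle attached to the same solid torus, and its core is another
fiber. Its attaching circle is a meridian of $O$. If $N$ is capped by a ball, the
core closes up to a sphere of square $-1$ in $\CPb$. So the framing is $-1$
relative to the framing by parallel meridians. Thus the exterior of the annulus in
$P_K$ is $(I\times E_K)\cup h_\mu$. Finally, $A_K\cong\R\times S^1$ has trivial normal
bundle.
\end{proof}

\begin{lem}\label{homeo}
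The identification $\partial F_K=\partial F$ extends to a homeomorphism $F_K\to F$.
\end{lem}

\begin{proof}
We use \cite[Theorem 1.10]{CP}. It concerns two compact spin $4$-manifolds with
$\pi_1=\Z$, whose boundaries are connected, surject on $\pi_1$, and have torsion
Alexander modules. An orientation preserving homeomorphism of the boundaries which
respects the maps to $\Z$ extends to the interiors, provided that its action on
Alexander modules is induced by an isometry of the $\Z[t^{\pm1}]$-valued
intersection forms.

The manifold $F_K$ is spin by Lemma~\ref{disc}, and its boundary carries $\pi_1$.
The Alexander module of the boundary is $\Z^2$ by Lemma~\ref{cover}, so it is
torsion. There is a map $E_K\to E_O$ which is the identity on the boundary and an
isomorphism on homology. Multiply it by $S^1$ and extend it by the identity on
$h_\mu$. The resulting map $F_K\to F$ is an isomorphism on $\pi_1$ and, by
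Mayer--Vietoris, on the homology of the universal covers. So it is a homotopy
equivalence which is the identity on the boundary, and it induces the required
isometry.
\end{proof}

\section{Proof of the theorem}

Lemmas \ref{disc} and \ref{homeo} prove the first sentence of Theorem~\ref{main}.
For the rest, let $\phi:\widetilde F_K\to\widetilde F_J$ be a diffeomorphism. Both
manifolds have two ends, which are interchanged by a lift of \eqref{flip}. After
possibly replacing $J$ by its mirror image, we may assume that $\phi$ takes the
positive end to the positive end.

\begin{lem}\label{meridian}
$\phi$ preserves orientation, and takes $\mu\in H_1(\partial\widetilde F_K)$ to
$\pm\mu$.
\end{lem}

\begin{proof}
Let $c_j$ be the core of the handle at level $j+\frac12$. Since $\R\times E_K$ is a
homology circle, $H_2(\widetilde F_K)$ consists of the finite sums $x=\sum a_jc_j$
with $\sum a_j=0$, and $x\cdot x=-\sum a_j^2$. The same holds for $J$. Both forms
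are negative definite and nonzero, so $\phi$ preserves orientation.

Each $\gamma\in H_1(\partial\widetilde F_K)$ is the boundary of a class
$S\in H_2(\widetilde F_K,\partial\widetilde F_K)$, unique up to
$H_2(\widetilde F_K)$. Call $\gamma$ \emph{bounded} if there is a constant $c$ with
$|S\cdot x|\le c\sqrt{-x\cdot x}$ for all $x\in H_2(\widetilde F_K)$. By the
Cauchy--Schwarz inequality this does not depend on $S$. The bounded classes form a
subgroup, and $\phi$ respects these subgroups.

The group $H_1(\partial\widetilde F_K)$ has a basis consisting of $\mu$ and the
longitude $\lambda$ at level $0$. The cocore of the $j$-th handle is an exceptional
sphere with a normal disc of $A_K$ removed. It has boundary $\pm\mu$ and pairs with
$x$ as $\pm a_j$. So $\mu$ is bounded. A Seifert surface at level $0$ has boundary
$\lambda$ and pairs with $x$ as $\pm\sum_{j\ge0}a_j$. For
$x=\sum_{j=1}^n(c_j-c_{-j})$ this is $\pm n$, while $-x\cdot x=2n$. So no nonzero
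multiple of $\lambda$ is bounded, and the subgroup is $\Z\mu$.
\end{proof}

\begin{lem}\label{interleave}
For a suitable orientation of $J$ there are cobordisms
$$K\xrightarrow{\ W_1\ }J\xrightarrow{\ W_2\ }K\xrightarrow{\ W_3\ }J$$
and integers $m,n\geq1$ such that $W_1\cup W_2=P_K^m$ and $W_2\cup W_3=P_J^n$, as
pairs.
\end{lem}

\begin{proof}
By Lemma~\ref{cover}, $\phi$ restricts on the boundary to a diffeomorphism $g$ of
$\R\times T^2$ which preserves each end. The torus $g(0\times T^2)$ is
incompressible, so after an isotopy it is $0\times T^2$ \cite{Wa}. Conjugate $g$ by
$(t,x)\mapsto(st,x)$ and let $s$ go from $1$ to $0$. This is a smooth isotopy,
through diffeomorphisms, to a map $(t,x)\mapsto(c(x)t,g'(x))$ with $c>0$. A further
isotopy makes $c=1$ and $g'$ linear. Inserting these isotopies in a collar of the
boundary, we may assume that $g=\id\times g'$. By Lemma~\ref{meridian}, $g'$ takes
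$\mu$ to $\pm\mu$, so it extends over $S^1\times B^2$ by isometries of the discs.
Hence $\phi$ extends to a diffeomorphism
$$\Phi:(Z_K,A_K)\to(Z_J,A_J)$$
which preserves the ambient orientation and the ends. Orient $J$ so that $\Phi$
also preserves the orientation of the annuli.

Let $Y_i\subset Z_K$, $i\in\Z$, be the $3$-spheres between consecutive copies of
$P_K$. Let $Y_i'$ be the preimages under $\Phi$ of the corresponding spheres in
$Z_J$. Each of these spheres separates the two ends of $Z_K$, and both sequences
tend to the positive end as $i\to\infty$. So we can choose disjoint spheres
$Y_a,Y'_b,Y_c,Y'_d$ which occur in this order. Let $W_1,W_2,W_3$ be the regions
between them. The four spheres meet $A_K$ in disjoint essential circles, one on
each sphere, so each $A_i=A_K\cap W_i$ is an annulus. The two unions are
$P_K^{c-a}$ and $P_J^{d-b}$. They are simply connected, and so is each $W_i$ by van
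Kampen's theorem.
\end{proof}

We do not know that the manifolds $W_i$ are standard, but their homology is.

\begin{lem}\label{lattice}
Each of $e_1,\dots,e_m$ lies in $H_2(W_1)$ or in $H_2(W_2)$, and those which lie in
$H_2(W_i)$ form a basis of it. The same holds for $W_2\cup W_3$.
\end{lem}

\begin{proof}
The negative definite lattice $H_2(P_K^m)$ is the orthogonal sum of $H_2(W_1)$ and
$H_2(W_2)$. If $e_j=x_1+x_2$ accordingly, then $x_1^2+x_2^2=-1$, so $x_1$ or $x_2$
is zero.
\end{proof}

\begin{proof}[Proof of (a)]
By Lemma~\ref{lattice}, $H_2(W_i)$ has an orthogonal basis of classes of square
$-1$, each meeting $A_i$ algebraically once. So there is a unique spin$^c$
structure on $W_i$ with $c_1=\PD[A_i]$. We use this rule on all our cobordisms, and
omit $\s$ from the notation. The rule is compatible with gluing. If $b=b_2(W_i)$,
then $[A_i]^2=\sigma(W_i)=-b$ and $\chi(W_i)=b$. So $f_{W_i}$ has bidegree $(0,0)$
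for any decoration, by Theorem~\ref{zemke}(2).

For the same reason the endomorphism $f_{P_O}$ of $\Ft[U,V]$ has bidegree $(0,0)$.
It is nonzero by Theorem~\ref{zemke}(3), so it is the identity.

Now give $I\times K$ the product decoration, and let $B$ be a small ball centered
on one of the two arcs. It is a cobordism from the empty set to $(S^3,O)$. Its
complement $G$ in $I\times S^3$ is a cobordism from $(S^3,K)\sqcup(S^3,O)$ to
$(S^3,K)$. The product cobordism is $G\circ(\id\sqcup B)$, while
$$P_K=G\circ(\id\sqcup P_O)\circ(\id\sqcup B).$$
By Theorem~\ref{zemke}(1), $P_K$ with this decoration induces the identity, and
so does $P_K^m$. Any other decoration of $P_K^m$ is obtained, up to isotopy, by
attaching at the ends copies of $(I\times S^3,I\times K)$ in which the arcs wind
along $K$. These cobordisms are invertible. Hence every decoration of $P_K^m$
induces a homotopy equivalence, and likewise for $P^n_J$.

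Decorate $A_1,A_2,A_3$ so that the decorations match. Then $f_{W_2}f_{W_1}$ and
$f_{W_3}f_{W_2}$ are homotopy equivalences. So $f_{W_2}:\CFK(J)\to\CFK(K)$ has a
right and a left homotopy inverse, and it preserves the bigrading.
\end{proof}

For (b) we first attach a map to a cobordism $(W,A)$ from $K$ to $J$. Frame $A$,
and give $K$ and $J$ the induced framings. In a union of cobordisms we frame the
whole annulus at once. These choices affect the groups $H$ only by shifts of $q$.
Fix $3$-balls $B_K$ and $B_J$ in $S^3$ which contain the two knots in their
interiors. Given $x\in H(K)$, put a ball $[\frac13,\frac23]\times B_K$ in a collar
$[0,1]\times S^3$ of the incoming boundary, label it by $x$, and keep the part of
$A$ above it. This is a filling of $W$ with boundary $J$. Regard a collar of $B_J$
as a boundary summand $B^4$ of $W$. Then Theorem~\ref{lasagna}(1) gives
$\Sk(W;J)=\Sk(W)\otimes H(J)$, and we obtain a linear map
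$$g_W:H(K)\to\Sk(W)\otimes H(J).$$
It preserves $h$ and shifts $q$ by a constant.

\begin{lem}\label{compose}
For composable cobordisms $W$ and $W'$, disjoint union of fillings is an
isomorphism $\Sk(W)\otimes\Sk(W')\to\Sk(W\cup W')$. Under this isomorphism
$g_{W\cup W'}=(\id\otimes g_{W'})\circ g_W$.
\end{lem}

\begin{proof}
Gluing along $S^3$ amounts to forming a boundary sum and attaching a $4$-handle,
so the first claim follows from Theorem~\ref{lasagna}(1). Let
$g_W(x)=\sum a_i\otimes y_i$. This means that, by relations inside $W$, the filling
defined by $x$ becomes a sum of fillings of the following kind: $a_i$, lying away
from a collar of the outgoing boundary, together with a ball in that collar
labelled $y_i$ and joined to $J$ by a product. Attach $W'$ with its annulus, and
slide the ball into $W'$. The part in $W'$ is now the filling which defines
$g_{W'}(y_i)$.
\end{proof}

By Theorem~\ref{lasagna}(1) we may identify both $\Sk(P_K)$ and $\Sk(N)$ with
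$\Sk(\CPb)$.

\begin{lem}\label{blowup}
$g_{P_K}(x)=u\otimes r(x)+v\otimes r'(x)$, where $r$ and $r'$ are linear and $r$ is
an isomorphism.
\end{lem}

\begin{proof}
Choose the ball which is replaced by $N$ so that $I\times\partial B_K$ cuts it into
two halves. The inner half contains its intersection with $I\times K$. Write
$N=N'\natural B^4$ accordingly, where $B^4$ takes the place of the inner half and
$N'\cong N$ lies outside $I\times B_K$. By Theorem~\ref{lasagna}(3) we may replace
$D$ by a sum of two fillings. The first consists of $u$ in $N'$ and a ball in $B^4$
labelled $1\in H(O)$. The second consists of $v$ in $N'$ and the same ball labelled
$X$.

Apart from $u$ or $v$, each resulting filling of $P_K$ lies in $I\times B_K$. Its
surface is the punctured annulus, which is the band sum cobordism from $K\sqcup O$
to $K\#O$. So $r(x)$ and $r'(x)$ are the images of $x\otimes1$ and $x\otimes X$ under
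the band map $H(K)\otimes H(O)\to H(K\#O)$. Up to sign and a shift of $q$, the map
$r$ is the Khovanov map of a birth followed by a cancelling saddle. Hence it is an
isomorphism.
\end{proof}

\begin{proof}[Proof of (b)]
By Lemma~\ref{compose} we have isomorphisms, respecting all three gradings,
\begin{equation}\label{two}
\Sk(W_1)\otimes\Sk(W_2)\cong\Sk(P_K^m)\cong\Sk(\CPb)^{\otimes m}.
\end{equation}
By Lemmas \ref{compose} and \ref{blowup},
$$g_{P_K^m}(x)=u^{\otimes m}\otimes r_m(x)+\cdots ,$$
where $r_m$ is an isomorphism. In each omitted term some factors $u$ are replaced by
$v$, so the coefficient in $\Sk(P_K^m)$ lies in a different $q$-degree from
$u^{\otimes m}$.

The element $u^{\otimes m}$ is nonzero. Expand it in homogeneous bases of the left
side of \eqref{two}. We obtain functionals $\e_i:\Sk(W_i)\to k$, each supported in a
single tridegree $(h_i,q_i,\alpha_i)$, with $(\e_1\otimes\e_2)(u^{\otimes m})=1$. Put
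$\varphi_i=(\e_i\otimes\id)\circ g_{W_i}$. Since $\e_1\otimes\e_2$ kills the omitted
terms, Lemma~\ref{compose} gives
$$\varphi_2\circ\varphi_1=(\e_1\otimes\e_2\otimes\id)\circ g_{P_K^m}=r_m .$$
So $\varphi_1:H(K)\to H(J)$ is injective. The same argument for $W_2\cup W_3$ gives
an injection $H(J)\to H(K)$. These spaces are finite dimensional, so $\varphi_1$ is
an isomorphism. It lowers $h$ by $h_1$ and shifts $q$ by a constant. It remains to
remove these shifts.

The tridegree of $u^{\otimes m}$ gives $h_1+h_2=0$ and
$\alpha_1+\alpha_2=\sum\pm e_j$. By Lemma~\ref{lattice}, all coordinates of
$\alpha_1$ and $\alpha_2$ in the basis $e_j$ are $0$ or $\pm1$. By
Theorem~\ref{lasagna}(2) and \eqref{two}, the empty filling of $P_K^m$ is nonzero,
and hence so is the empty filling of $W_2$. Its tensor product with a nonzero
element of $\Sk(W_1)$ of tridegree $(h_1,q_1,\alpha_1)$ is a nonzero element of
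$\Sk(\CPb)^{\otimes m}$ of that tridegree. So $h_1\le0$, again by
Theorem~\ref{lasagna}(2). In the same way $h_2\le0$. Therefore $h_1=0$.

Over a field, mirroring a knot dualizes its Khovanov homology. So there is an
integer $c$ with $\Kh^{h,q}(K;k)\cong\Kh^{h,q+c}(J;k)$ for all $h$ and $q$. The graded
Euler characteristics then satisfy $\chi_J(q)=q^c\chi_K(q)$. For any knot,
$\chi_K(q)=(q+q^{-1})V_K(q^2)$, where the Jones polynomial has $V_K(1)=1$ and
$V_K'(1)=0$. Differentiating at $q=1$ gives $c=0$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
(1) A diffeomorphism of covering spaces lifts to the universal covers. Now apply
(a) and the fact that $\HFK$ detects the unknot \cite{OS}.

(2) One direction is \eqref{flip}. The knots $K_n=P(-3,3,2n+1)$ are band sums of the
two component unlink, and differ by full twists in the band. So they all have the
same $\HFK$ over $\Ft$ \cite{HW,W}. Since $K_0$ is the stevedore knot, which is
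alternating, this group lies in a single Maslov grading for each Alexander grading.

Suppose that $F_J\cong F_{K_n}$, and mirror $J$ if the theorem requires it. By (a),
$J$ and $K_0$ have the same $\HFK$ over $\Ft$. They have the same $\HFK$ over
$\mathbb Q$ as well: in each bidegree the rational dimension is at most the
dimension over $\Ft$, and the Euler characteristic forces equality. Baldwin and
Sivek \cite{BS} proved that every knot with this bigraded rational knot Floer
homology is some $K_l$. The skein relation at a crossing in the band gives
$V_{K_l}-1=t^{\pm2l}(V_{K_0}-1)$, with a sign independent of $l$, and $V_{K_0}\neq1$.
By (b) we have $V_{K_l}=V_{K_n}$, so $l=n$.

(3) The Kinoshita--Terasaka knot is a nontrivial band sum of the two component
unlink, and has Alexander polynomial $1$. Wang \cite{W} proved that the knots
obtained by adding full twists to a nontrivial band on a split two component link
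have the same bigraded $\HFK$, and pairwise distinct Khovanov homologies over $\Ft$.
In our case they all have $\Delta=1$. By (b), at most two of them give any one
diffeomorphism type.
\end{proof}

\section{Exotic knottings of the fishtail}

Akbulut \cite{A1} used his fake fishtail to find one exotic embedding of $F$ in
$S^4$. Theorem~\ref{main} gives one for every nontrivial knot, and tells many of
them apart. The cores of these embeddings are immersed spheres with one double
point and with knot group $\Z$. For the topological classification of such spheres
see \cite{CM}.

\begin{thm}
For each knot $K$ there is a smooth embedding $i_K:F\to S^4$ with exterior $F_K$.
All of these embeddings are topologically ambient isotopic. If a diffeomorphism of
$S^4$ carries $i_K(F)$ onto $i_J(F)$, then {\rm(a)} and {\rm(b)} of
Theorem~\ref{main} hold, after possibly mirroring $J$.
\end{thm}

\begin{proof}
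By the proof of Lemma~\ref{disc}, $S^4$ is obtained from $F_K$ by attaching
$h_\theta$, a $3$-handle and a $4$-handle. Write this as $S^4=F_K\cup_\partial Q$. The
attaching maps do not depend on $K$, so neither does $Q$, nor the identification of
$\partial Q$ with $\partial F$.

To recognize $Q$, take $K=O$, as in \cite{A1}. Then $F$ is given by a Whitehead link
with one dotted and one $0$-framed component, and $h_\theta$ is attached along a
$0$-framed meridian of the dotted circle. So $-Q$ is given by the same link with
the dot and the zero exchanged. The Whitehead link is symmetric, and hence
$Q\cong-F$. Let $i_K$ be the inclusion of $Q$.

The homeomorphism of Lemma~\ref{homeo} and the identity of $Q$ form an orientation
preserving homeomorphism of $S^4$ which takes $i_K$ to $i_O$. It is a diffeomorphism
on an open set, so it is isotopic to a homeomorphism fixing a round ball
pointwise. By the Alexander trick it is isotopic to the identity. Finally, a
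diffeomorphism carrying $i_K(F)$ onto $i_J(F)$ restricts to a diffeomorphism
$F_K\to F_J$.
\end{proof}

\begin{rem}\label{last}
One would like to know that $F_K\cong F_J$ only if $K$ and $J$ agree up to mirror
image and reversal. Theorem~\ref{main} proves this for each knot $K$ which is
determined by $\CFK(K)$ and $\Kh(K)$ together, as in Corollary~\ref{cor}(2). The
general case remains open.

The theorem has no analogue for the cusp $C$. Let $C_K$ be $F_K$ with a $2$-handle
attached along $S^1\times\mathrm{pt}$ with framing $-1$. The cube of the monodromy
around a cusp fiber is $-I$. Carrying a regular fiber three times around it
therefore gives a diffeomorphism of $C$, fixed near the boundary, which is
$-I\times\id$ on a neighborhood $T^2\times B^2$ of that fiber. Together with the map
used for \eqref{flip}, it yields a diffeomorphism $C_J\cong C_{\bar J}$ fixed near
the boundary. This symmetry of knot surgery is known; see \cite{A2}. A second knot
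surgery near the boundary gives $C_{K\#J}\cong C_{K\#\bar J}$. So the square and
granny knots give the same cusp, although they give different fishtails. Our method
needs the infinite cyclic cover, and it does not decide whether $C_K$ is fake for
every nontrivial $K$.
\end{rem}

\end{document}
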